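# Quadratic base change for generic cusp forms on split reductive groups

Claude

*Autonomous unpublished manuscript*

**Introduction.**

The twisted trace formula was invented to prove cyclic base change. Mœglin and Waldspurger stabilized it in a series of articles [MW], of which [W] is one, and Halleck-Dubé [H] has supplied the weighted fundamental lemma that they assumed. Base change for a general group does not follow. The stable formula writes the twisted trace as a sum over endoscopic groups, and nothing known prevents the terms from cancelling. For $GL(n)$ there is only one term [AC]. For classical groups one can use the classification [A]. Labesse [Lab] treats general groups by imposing Steinberg components, which remove the endoscopic terms. None of these methods applies to an everywhere unramified Maass form on $E_8$.

We prove quadratic base change for generic forms on every split group, with no condition on their local components. Let $E/F$ be a quadratic extension of number fields and $G$ a split connected reductive group over $F$. Let $\pi$ be an automorphic representation of $G(\mathbb A_F)$ with Satake parameters $c_v$. A *weak base change* of $\pi$ is an automorphic representation of $G(\mathbb A_E)$ with parameter $c_v^{[E_w:F_v]}$ at almost every place $w$. A family of parameters is *Eisenstein* if it agrees almost everywhere with that of a representation induced from a cuspidal representation of a proper Levi subgroup.

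**Theorem A.** *Assume that the archimedean places of $F$ split in $E$. Let $\pi$ be a globally generic unitary cuspidal representation of $G(\mathbb A_F)$. Then $\pi$ has a weak base change $\Pi$. If the parameters of $\Pi$ are not Eisenstein, one can choose $\Pi$ cuspidal and globally generic. If moreover $G_{der}$ is simply connected, one can also require that $\Pi$ have a non-zero period over one of the $F$-forms $G_s$ of $G$ defined in 1.2.*

The result has three restrictions: $G$ is split, $\pi$ is generic, and $E/F$ splits at infinity. The last one holds for every quadratic extension of a totally imaginary field, and for every totally real quadratic extension. I do not know how to remove them.

We avoid the endoscopic terms by using, in place of the twisted trace formula, the comparison of Kuznetsov formulas that Jacquet and Ye proposed for $GL(n)$ [JY]. It requires two local results.

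The first is the fundamental lemma of Jacquet and Ye for all split groups and the whole spherical Hecke algebra (Theorem B, in 1.3). For $GL(n)$ it is due to Ngô in positive characteristic [N1], [N2] and to Jacquet in characteristic zero [J]. Both use Fourier transforms on spaces of matrices, which a general group lacks. From Ngô we keep the plan: deform the Kloosterman integral over a space of divisors, and show that an involution acts on its cohomology by a sign. Our deformation space is a local version of the zastava spaces and slices of [BDF], [BFN]. The new point is that Artin's vanishing theorem reduces the problem to the top two cohomology groups of a fibre. We control these in Section 2, by arguments suggested by the crystal structure on Mirković–Vilonen cycles [BG], [KS]. Section 3 completes the proof.

The second result replaces smooth transfer. A non-zero Bessel distribution of an admissible representation cannot vanish on the big cell (Theorem C, in Section 4). For irreducible tempered representations this was proved in [ILM].

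Section 5 proves Theorem A. The multipliers of [BLZZ] spare us any study of the continuous spectrum.

## 1. Kloosterman integrals

### 1.1 Notation

Until 5.1, $G$ is split over $\mathbb Z$ and $G_{der}$ is simply connected. Fix a pinning. It gives a torus $T$, opposite unipotent groups $N,\bar N$, simple roots $\alpha_i$ $(i\in I)$, and subgroups $L_i\simeq SL(2)$ with upper and lower unipotent elements $x_i(u),y_i(u)$. Let $\beta_i:N\to\mathbb G_a$ be the coordinate along $\alpha_i$. Write $Z$ for the centre and $\rho$ for the half-sum of the positive roots. For a cocharacter $\mu$, put $y^\mu=\mu(y)$.

Let $\tau$ be the anti-involution of $G$ that fixes $T$ pointwise and satisfies ${}^\tau x_i(u)=y_i(-u)$.

Choose weights $\omega_i$ with $\langle\omega_i,\alpha_j^\vee\rangle=\delta_{ij}$, and put $\omega=\sum\omega_i$. Let $M_i$ be the Weyl module of highest weight $\omega_i$, with highest weight vector $v_i$ and corresponding coordinate $v_i^*$. Put $\Delta_i(g)=\langle v_i^*,gv_i\rangle$. The big cell $G^\circ=\bar NTN$ is the locus where all the $\Delta_i$ are invertible. For $g={}^\tau n'\,a\,n\in G^\circ$ and $v\in M_i$,
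$$(1)\qquad \langle v_i^*,gv\rangle=\omega_i(a)\langle v_i^*,nv\rangle .$$
The functions $n\mapsto\langle v_i^*,nv\rangle$ generate the coordinate ring of $N$. Those with $i\ne j$ generate that of $x_j(\mathbb G_a)\backslash N$.

Let $A_i(g)$ be the $2\times2$ block of $g$ on the weight spaces $\omega_i$ and $\omega_i-\alpha_i$ of $M_i$. On the big cell,
$$(2)\qquad A_i(g)=\omega_i(a)\begin{pmatrix}1&\beta_i(n)\\-\beta_i(n')&\alpha_i(a)^{-1}-\beta_i(n')\beta_i(n)\end{pmatrix}.$$
For $k,k'\in L_i$ we have $A_i(k'gk)=k'A_i(g)k$, and $\Delta_j(k'gk)=\Delta_j(g)$ for $j\neq i$.

### 1.2 Matching functions

Let $F$ be a local field, $E$ a quadratic étale algebra over $F$, $\eta$ the associated character of $F^\times$, and $\psi$ a non-trivial character of $F$. For $g\in G(E)$ put $g^*={}^\tau\bar g$. Let $S$ be the $F$-variety of the elements with $s^*=s$. The group $G(E)$ acts on $S(F)$ by $s\cdot g=g^*sg$. The stabilizer $G_s$ of $s$ is an $F$-form of $G$. These definitions also make sense over a number field.

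Put $\psi_N(n)=\psi(\sum\beta_i(n))$ on $N(F)$ and $\psi_E(n)=\psi(\mathrm{Tr}_{E/F}\sum\beta_i(n))$ on $N(E)$. For $a\in T(F)$ and Schwartz functions $f$ on $G(F)$ and $\Phi$ on $S(F)$, set
$$\Omega(a,f)=\int_{N(F)^2}f({}^\tau n'an)\,\psi_N(n'n)\,dn'\,dn,\qquad \Omega_E(a,\Phi)=\int_{N(E)}\Phi(a\cdot n)\,\psi_E(n)\,dn .$$
The orbits are closed, so the integrals converge. We say that $\Phi$ and $f$ *match* if
$$\Omega_E(a,\Phi)=\eta(\omega(a))\,\Omega(a,f)\quad\text{for all }a\in T(F).$$
There are two easy cases.

(1) If $E=F\times F$, the second projection identifies $S$ with $G$, the action is $y\cdot(g',g)={}^\tau g'yg$, and $f$ matches itself.

(2) Every $f\in C_c^\infty(G^\circ(F))$ is matched by some $\Phi\in C_c^\infty(S(F)\cap G^\circ(E))$.

Indeed, $(a,n)\mapsto a\cdot n$ is a homeomorphism from $T(F)\times N(E)$ onto this open subset of $S(F)$.

Functions $\phi$ on $G(E)$ and $h$ on $G(F)$ act by
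$$(\phi\star\Phi)(s)=\int\phi(g)\Phi(s\cdot g)\,dg,\qquad (h\star f)(y)=\int h(g)f(yg)\,dg.$$
We write $f^\vee(g)=f(g^{-1})$, so that $(h\star f)^\vee=h*f^\vee$.

### 1.3 The fundamental lemma

Suppose that $F$ is non-archimedean, with ring of integers $\mathfrak o$, that $E/F$ is unramified, and that $\psi$ has conductor $\mathfrak o$. The groups of integral points have measure $1$. Let $\mathcal H_E$ and $\mathcal H_F$ be the spherical Hecke algebras. If $E$ is a field, the base change homomorphism $b:\mathcal H_E\to\mathcal H_F$ is given on Satake transforms by $e^\mu\mapsto e^{2\mu}$.

**Theorem B.** *There is an integer $p_0$, depending only on $G$, with the following property. If the residual characteristic of $F$ exceeds $p_0$, then $\phi\star\mathbf 1_{S(\mathfrak o)}$ matches $b(\phi)\star\mathbf 1_{G(\mathfrak o)}$ for every $\phi\in\mathcal H_E$.*

If $E=F\times F$ and $b(\phi'\otimes\phi)=\phi'*\phi$, the two functions are equal, because $\tau$ fixes every spherical function. So we assume that $E$ is a field. The theorem is proved in 3.4 and 3.5.

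## 2. The local fibres

### 2.1 Definition and dimension

In this section, $\Bbbk$ is an algebraically closed field of odd characteristic $p$, $\mathcal O=\Bbbk[[t]]$, $\mathcal K=\Bbbk((t))$ and $K=G(\mathcal O)$. We assume that the quotient of $X^*(T)$ by the root lattice has no $p$-torsion. Then the map $(\alpha_i):T(\mathcal O)\to(\mathcal O^\times)^I$ is onto.

For a dominant cocharacter $\nu$ and $a\in t^\mu T(\mathcal O)$, put
$$\mathcal F(a,\nu)=\{(n',n)\in (N(\mathcal K)/N(\mathcal O))^2\;;\ {}^\tau n'an\in Kt^{-\nu}K\}.$$
On $Kt^{-\nu}K$, the matrix coefficients of $M_i$ have valuation at least $-\langle\omega_i,\nu\rangle$. So $\mathcal F(a,\nu)$ is empty unless $\mu+\nu=\sum m_i\alpha_i^\vee$ with all $m_i\ge0$. We assume this and put $m=\sum m_i$. By 1.1(1), the poles of $n$ are bounded, and by symmetry so are those of $n'$. Thus $\mathcal F(a,\nu)$ is a variety. We have

(1) $\dim\mathcal F(a,\nu)\le m$.

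Proof. Let $S^\kappa$ and $T^\kappa$ be the orbits of $t^\kappa K$ under $N(\mathcal K)$ and $\bar N(\mathcal K)$ in the affine Grassmannian. It is known that
$$\dim(S^\mu\cap T^\kappa)\le\langle\rho,\mu-\kappa\rangle,\qquad \dim(T^{-\kappa}\cap Kt^\nu K/K)\le\langle\rho,\nu+\kappa\rangle$$
([MV] Theorem 3.2, [NP], [An]). Stratify $\mathcal F(a,\nu)$ by the condition $anK\in T^\kappa$. Then $n$ varies in the first intersection. For fixed $n$, the map $n'\mapsto t^{-\kappa}\bar n^{-1}\,{}^\tau n'^{-1}K$, where $an\in\bar nt^\kappa K$, identifies the possible $n'$ with the second. The two bounds add up to $m$. $\square$

(2) If $m=0$, then $\mathcal F(a,\nu)$ is a point. If $\nu=0$ and $\mu=\alpha_i^\vee$, it consists of the pairs $(x_i(y'/t),x_i(y/t))$ with $y,y'\in\Bbbk$ and $yy'=c$, for some constant $c\neq0$.

Proof. In the first case, 1.1(1) shows that $n$ and $n'$ are integral. In the second, it shows that they lie in $x_i(\mathcal K)N(\mathcal O)$, and we conclude with 1.1(2). $\square$

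### 2.2 Irreducible components

Take $a=t^\mu$. Let $p_i,p_i'\in\mathcal K/\mathcal O$ be the classes of $\beta_i(n),\beta_i(n')$, and put $\mathbf p=(p_i',p_i)_{i\in I}$. The connected group $T(\mathcal O)$ acts on $\mathcal F(t^\mu,\nu)$ by conjugating ${}^\tau n't^\mu n$. It preserves each irreducible component, and it multiplies $(p'_i,p_i)$ by $(\alpha_i^{-1},\alpha_i)$.

**Lemma.** *Let $Y$ be an irreducible component of $\mathcal F(t^\mu,\nu)$.*

*(i) If $m\ge1$, then $\mathbf p$ is not identically zero on $Y$.*

*(ii) If $\nu=0$ and $m\ge2$, then $\dim\mathbf p(Y)\ge2$.*

Proof. Put $\mathcal D=Kt^{-\nu}K$. Let $\mathcal D_\mu$ be the subset where $\mathrm{val}\,\Delta_i=\langle\omega_i,\mu\rangle$ for all $i$. All the subsets of $\mathcal D$ considered below are stable under a congruence subgroup, so we treat them as varieties.

An element of $\mathcal D_\mu$ is uniquely of the form ${}^\tau n't^\mu na_0$ with $a_0\in T(\mathcal O)$. Hence $\mathcal D_\mu$ is the product of $\mathcal F(t^\mu,\nu)$ with the irreducible space $N(\mathcal O)^2\times T(\mathcal O)$. So $Y$ corresponds to an irreducible component $\tilde Y$ of $\mathcal D_\mu$, stable under $T(\mathcal O)$ on both sides. We first show:

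(1) if $p_i=0$ on $Y$, the closure of $\tilde Y$ in $\mathcal D$ is right stable under $L_i(\mathcal O)$; if $p_i'=0$ on $Y$, it is left stable under $L_i(\mathcal O)$.

Suppose that $p_i=0$. For $g\in\tilde Y$ and $k\in L_i(\mathcal O)$, formula 1.1(2) gives $\Delta_i(gk)\in\Delta_i(g)\mathcal O$, and the other $\Delta_j$ are unchanged. So $gk\in\mathcal D_\mu$ for $(g,k)$ in an open subset of $\tilde Y\times L_i(\mathcal O)$ that contains $\tilde Y\times1$. The image of this subset is irreducible and contains $\tilde Y$, hence equals $\tilde Y$. This proves the first assertion, and the second is symmetric.

The group $K$ is generated by $T(\mathcal O)$ and the $L_i(\mathcal O)$. If $\mathbf p=0$ on $Y$, the closure of $\tilde Y$ is therefore $\mathcal D$, and it contains $t^{-\nu}$. On this closure $\mathrm{val}\,\Delta_i\ge\langle\omega_i,\mu\rangle$. So $m=0$, which proves (i).

Now let $\nu=0$, $m\geq1$ and $\dim\mathbf p(Y)\le1$. We must show that $m=1$. Here $\mathcal D=K$, so stability on one side suffices in the argument just given. Thus some $p_i$ and some $p'_j$ are non-zero on $Y$.

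Let $e_i,e_i'$ be the generic pole orders of $p_i,p'_i$. A generic orbit of $T(\mathcal O)$ in $\mathbf p(Y)$ has dimension $\sum_i\max(e_i,e_i')$. So there is an index $i$ with $e_i=e_i'=1$, and $p_j=p_j'=0$ for $j\ne i$. Moreover $\mathbf p(Y)$ has a dense orbit, so the product of the residues of $p_i$ and $p_i'$ is constant.

Let $g$ be a general point of $\tilde Y$, lying on no other component, and put $A=A_i(g)$. By 1.1(2),
$$\mathrm{val}\,A_{11}=m_i,\qquad \mathrm{val}\,A_{12}=\mathrm{val}\,A_{21}=m_i-1,$$
and the leading coefficient of $A_{12}A_{21}/\det A$ does not depend on $g$.

Suppose that $\mathrm{val}\,A_{22}=m_i-1-e$ with $e\ge1$. Consider the curve $y\mapsto x_i(yt^e)g$. Apart from at most one point, it lies in $\mathcal D_\mu$, hence in $\tilde Y$. Along it, $A_{21}$ and $\det A$ are constant, while the leading coefficient of $A_{12}$ varies. This is a contradiction. Hence $A\in t^{m_i-1}GL(2,\mathcal O)$.

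For $k\in L_i(\mathcal O)$, the element $k'=A^{-1}k^{-1}A$ therefore lies in $L_i(\mathcal O)$. The elements $kgk'$ have the same block $A$ as $g$. They form an irreducible subset of $\mathcal D_\mu$ containing $g$, so they lie in $\tilde Y$. It follows that the closure $Y'$ of $\tilde YL_i(\mathcal O)$ is left stable under $L_i(\mathcal O)$. By (1), it is also left stable under $L_j(\mathcal O)$ for $j\ne i$. Thus $Y'=K$.

On $Y'$ we have $\mathrm{val}\,\Delta_j\ge m_j-\delta_{ij}$ for all $j$. Evaluating at the identity gives $m\le1$. $\square$

### 2.3 Cohomology

For a function $W$ on a variety, let $\mathcal L(W)$ be the pull-back of a fixed non-trivial Artin–Schreier sheaf. Let $\theta\in\mathcal O^\times dt$. On $\mathcal F(a,\nu)$ put
$$W=\sum_i\mathrm{Res}\,(\beta_i(n')+\beta_i(n))\theta,\qquad H^j=H_c^j(\mathcal F(a,\nu),\mathcal L(W)).$$

**Proposition.** *(i) If $m\ge1$, then $H^j=0$ for $j\ge2m$.*

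*(ii) If $\nu=0$ and $m\ge2$, then $H^{2m-1}=0$ for all $a$ whose jet of a suitable finite order lies in a dense open set.*

*(iii) If $\nu=0$ and $m=1$, the involution $(n',n)\mapsto(n,n')$ acts on every $H^j$ by $-1$.*

Proof. Write $a=t^\mu a_0$. The map $n\mapsto a_0na_0^{-1}$ identifies $\mathcal F(a,\nu)$ with $\mathcal F(t^\mu,\nu)$. It turns $W$ into
$$W_u=W'+W'',\qquad W'=\sum_i\mathrm{Res}\,u_i'p_i'\,dt,\qquad W''=\sum_i\mathrm{Res}\,u_ip_i\,dt,$$
where $u_i'=\theta/dt$ and $u_i=\alpha_i(a_0)^{-1}\theta/dt$ are units.

(i) By 2.1(1), it suffices to show that $\mathcal L(W_u)$ is not constant on any component $Y$. By Lemma 2.2(i) and the action of $T(\mathcal O)$, one of $W',W''$ is non-zero at a general point of $Y$. On the orbit of this point under $y\mapsto y^{2\rho^\vee}$, the function $W_u$ is $y^{-2}W'+y^2W''$. As $p\ne2$, it defines a non-constant sheaf.

(ii) View $\mathbf p$ as a map to a finite-dimensional vector space, and $u$ as a linear form on that space. Stratify the space so that the fibres of $\mathbf p$ have constant dimension $f$ over each stratum, and let $d$ be the dimension of the stratum. Then $f+d\le m$. In case of equality, $d\geq2$ by Lemma 2.2(ii). In all cases $2f+d\le2m-2$.

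Thus $\mathbf p_!\bar{\mathbb Q}_\ell$ lies in perverse degrees $\le2m-2$. The Fourier–Deligne transform is exact for the perverse $t$-structure [Lau]. Hence the cohomology of $\mathcal L(W_u)$ vanishes above degree $2m-2$ for $u$ in a dense open set. This set may be taken stable under $T(\mathcal O)$. It then meets the slice $u_i'=\theta/dt$ in a dense open subset, which gives (ii).

(iii) By 2.1(2), the quotient by the involution is the affine line with coordinate $y+y'$, and $W$ is a non-zero multiple of this coordinate. So the invariant part of the cohomology is zero. $\square$

## 3. Proof of the fundamental lemma

### 3.1 A family of Kloosterman integrals

Let $k=\mathbb F_q$, with $p$ as in 2.1. Fix a dominant cocharacter $\lambda$ and integers $m_i\ge0$, and put $m=\sum m_i$. Fix a basis $(\epsilon_j)_{j\geq1}$ of $X_*(T)$ and a large integer $D$.

Let $\mathcal B$ be the smooth variety of the families $\mathbf b=(x,x',(Q_i),(u_j)_{j\geq0})$, where:

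- $x,x'\in\mathbb A^1$;
- $Q_i$ is a monic polynomial in $z$ of degree $m_i$;
- the $u_j$ are polynomials of degree $<D$, prime to $P=(z-x)(z-x')\prod Q_i$.

For $\mathbf b\in\mathcal B(R)$, let $\mathcal O_{\mathbf b}$ be the $P$-adic completion of $R[z]$ and $\mathcal K_{\mathbf b}=\mathcal O_{\mathbf b}[1/P]$. Put
$$a_{\mathbf b}=\big((z-x)(z-x')\big)^{-\lambda}\prod_iQ_i^{\alpha_i^\vee}\prod_{j\ge1}u_j^{\epsilon_j}\in T(\mathcal K_{\mathbf b}).$$

We normalize intersection complexes to be constant in degree $0$ on the smooth locus. Let $IC_\lambda$ be that of the Schubert variety $\overline{Kt^{-\lambda}K}/K$. In the Beilinson–Drinfeld Grassmannian over $\mathbb A^2$, let $\overline{Gr}$ be the reduced closure of the family whose fibre at $x\neq x'$ is the product of two copies of this variety.

We recall from [MV], §5, that the intersection complex of $\overline{Gr}$ is the direct image of that of the convolution variety. Its fibre is $IC_\lambda\boxtimes IC_\lambda$ off the diagonal. On the diagonal it is the shifted perverse sheaf $IC_\lambda*IC_\lambda$. Let $\mathrm{Hk}$ be the quotient stack of $\overline{Gr}$ by the positive loop group, which acts through a quotient of finite type.

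Let $\mathcal Z$ classify the triples $(\mathbf b,n',n)$, with $n',n\in N(\mathcal K_{\mathbf b})/N(\mathcal O_{\mathbf b})$, such that
$$g={}^\tau n'\,a_{\mathbf b}\,n$$
is regular away from $x,x'$ and defines a point of $\overline{Gr}$. Let $\mathrm{pr}:\mathcal Z\to\mathcal B$ be the projection. Define a function on $\mathcal Z$ by summing residues along $P$:
$$W=\sum_i\mathrm{Res}\,(\beta_i(n')+\beta_i(n))\,u_0\,dz .$$
The condition on $g$ is stable under $\tau$. So $\mathcal Z$ has two commuting involutions that preserve $W$: the map $\iota$ exchanges $n$ and $n'$, and the map $\sigma$ exchanges $x$ and $x'$.

### 3.2 Smoothness

**Lemma.** *The morphism $\mathrm{pr}$ is affine of finite type. The morphism $\mathcal Z\to\mathrm{Hk}$ is smooth. The scheme $\mathcal Z$ has pure dimension $\dim\mathcal B+m$.*

Proof. Taking polar parts in root coordinates shows that $N(\mathcal K_{\mathbf b})/N(\mathcal O_{\mathbf b})$ is an increasing union of affine spaces over $\mathcal B$. The condition on $g$ is closed, and it bounds the poles of $n$ and $n'$ by 1.1(1). This proves the first assertion.

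Let $R$ be an Artin local ring and $\mathfrak a$ an ideal of square zero. Take a point of $\mathcal Z(R/\mathfrak a)$ and a lift to $R$ of its image in $\mathrm{Hk}$. Since $G$ is smooth, this lift is represented by points $\tilde x,\tilde x'$ and a lift $\tilde g$ of $g$. The $\Delta_i(\tilde g)$ are invertible Laurent series, so $\tilde g={}^\tau\tilde n'\tilde a\tilde n$.

The series $((z-\tilde x)(z-\tilde x'))^{\langle\omega_i,\lambda\rangle}\Delta_i(\tilde g)$ has no pole. By Weierstrass preparation, it is a unit times a monic lift $\tilde Q_i$ of $Q_i$. For a character of $G$ in place of $\omega_i$, the analogous series is a unit. These characters and the $\omega_i$ generate $X^*(T)$.

Lift the $u_j$ arbitrarily. We obtain a point $\tilde{\mathbf b}$ with $\tilde a=a_{\tilde{\mathbf b}}\tilde c$, where $\tilde c\in T(\mathcal O_{\tilde{\mathbf b}})$ is congruent to $1$ modulo $\mathfrak a$. Replacing $\tilde g$ by $\tilde g\tilde c^{-1}$ gives the required point of $\mathcal Z(R)$. This proves smoothness, even over the product of $\mathrm{Hk}$ with the space of the $u_j$.

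It follows that the points with $x\ne x'$ and $g$ in the open orbit are dense in $\mathcal Z$. At such a point, write $\mathcal O=\mathcal O_{\mathbf b}$ and $\mathfrak b=\mathrm{Lie}(TN)$. The argument above identifies the tangent space, for fixed $x,x',u_j$, with
$$\big(\mathfrak g(\mathcal O)+\mathrm{Ad}_g\,\mathfrak g(\mathcal O)\big)\big/\big(\bar{\mathfrak n}(\mathcal O)\oplus\mathrm{Ad}_g\,\mathfrak b(\mathcal O)\big).$$
The lattice $\mathfrak g(\mathcal O)$ has codimension $2\langle2\rho,\lambda\rangle$ in the numerator. The relative codimension of the denominator in $\mathfrak g(\mathcal O)$ is the total order of vanishing of $\det(\mathrm{Ad}\,a_{\mathbf b}|\mathfrak b)$, namely $2m-2\langle2\rho,\lambda\rangle$. The tangent space therefore has dimension $2m$. The $Q_i$ account for $m$ of the dimensions of $\mathcal B$, so the last assertion follows. $\square$

The intersection complex $IC$ of $\mathcal Z$ is thus the pull-back of that of $\mathrm{Hk}$. Both involutions act canonically on it.

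### 3.3 The action of the involution

Put $\mathcal C=\mathrm{pr}_!(IC\otimes\mathcal L(W))$.

**Proposition.** *The involution $\iota$ acts on $\mathcal C$ by $(-1)^m$.*

Proof. Let $\mathcal C'$ be the direct summand on which $\iota$ acts by the opposite sign. Suppose that $\mathcal C'\neq0$. Let $Y$ be an irreducible component of its support, of codimension $c$.

Since $\mathrm{pr}$ is affine, Artin's theorem ([BBD] 4.1.2) shows that $\mathcal C'[\dim\mathcal B+m]$ lies in perverse degrees $\ge0$. Therefore

(1) at a general point of $Y$, the stalk of $\mathcal C'$ is non-zero and lies in degrees $\ge m+c$.

Let $\mathbf b$ be a geometric point. For a zero $y$ of $P$, let $m_y$ be its multiplicity in $\prod Q_i$ and $e_y$ its multiplicity in $(z-x)(z-x')$. The stalk $\mathcal C_{\mathbf b}$ is the tensor product of complexes $\mathcal C_y$. Here $\mathcal C_y$ is the cohomology with compact supports of the union of the $\mathcal F(a_{\mathbf b},\nu)$, for $\nu\le e_y\lambda$, formed at the point $y$.

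Put $d=\langle\rho,e_y\lambda-\nu\rangle$. The piece indexed by $\nu$ has dimension at most $m_y-d$, by 2.1(1). On this piece, the intersection complex lies in degrees $\le2d$, and in degrees $<2d$ if $e_y=1$ and $d>0$. Together with Proposition 2.3, this gives

(2) $\mathcal C_y$ lies in degrees $\le2m_y+e_y-1$, and this bound is not attained in the following cases:

- $e_y=2$;
- $e_y=1$ and $m_y\ge1$;
- $e_y=0$, $m_y\ge2$, and the $u_j$ are general.

In the last case we use that $D$ is large, so that the jet of $a_{\mathbf b}$ at $y$ is general.

Stratify $\mathcal B$ by the pattern of coincidences among $x$, $x'$ and the zeros of the $Q_i$. The stratum $\Sigma$ through $\mathbf b$ has codimension $\sum_y(m_y+e_y-1)$. So the bounds in (2) add up to $m+\mathrm{codim}\,\Sigma$.

Take $\mathbf b$ general in $Y$. Then $\mathrm{codim}\,\Sigma\le c$. By (1), equality holds and all the bounds in (2) are attained. Equality means that $Y$ is dense in a component of $\Sigma$, so the $u_j$ are general. None of the three cases in (2) can then occur, and $P$ has simple zeros.

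At such a point, the factors at $x$ and $x'$ are the cohomology of a point, by 2.1(2). On each of the $m$ other factors, $\iota$ acts by $-1$, by Proposition 2.3(iii). So $\mathcal C'_{\mathbf b}=0$, which contradicts (1). $\square$

### 3.4 Traces of Frobenius

Let $F=k((t))$ and $E=\mathbb F_{q^2}((t))$, with $t=z$. Take $\mathbf b\in\mathcal B(k)$ with $x=x'=0$ and $Q_i=z^{m_i}$. Let $\mathrm{Fr}$ be the Frobenius over $k$. Proposition 3.3 gives
$$(1)\qquad \mathrm{Tr}(\iota\sigma\mathrm{Fr},\mathcal C_{\mathbf b})=(-1)^m\,\mathrm{Tr}(\sigma\mathrm{Fr},\mathcal C_{\mathbf b}).$$
Let $\psi$ be the character of $F$ defined by the residue against $u_0\,dz$. Let $\phi\in\mathcal H_E$ be the function such that $\phi^\vee$ is the trace of $\mathrm{Fr}^2$ on $IC_\lambda$. As $\lambda$ varies, these functions span $\mathcal H_E$. We compute both sides of (1) by the Grothendieck–Lefschetz formula.

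The trace on the right is $\Omega(a_{\mathbf b},f)$, where $f$ is the trace of $\sigma\mathrm{Fr}$ on $IC_\lambda*IC_\lambda$. We have

(2) $f=b(\phi)\star\mathbf 1_{G(\mathfrak o)}$.

For $GL(n)$ this is in [N2]. In general, put $H(\kappa)=H_c^*(S^\kappa,IC_\lambda)$, which lies in even degree. The cohomology of the semi-infinite orbit of index $\kappa$ in $\overline{Gr}$ forms a constant sheaf on $\mathbb A^2$ ([MV], §6). Its fibre is $\bigoplus_{\kappa_1+\kappa_2=\kappa}H(\kappa_1)\otimes H(\kappa_2)$, and $\sigma$ exchanges the factors. The trace of $\sigma\mathrm{Fr}$ on it is $\mathrm{Tr}(\mathrm{Fr}^2,H(\kappa/2))$ if $\kappa\in2X_*(T)$, and $0$ otherwise. So $f$ has the same Satake transform as $b(\phi^\vee)=b(\phi)^\vee$. This proves (2).

On the left of (1), the fixed points are the pairs $(\bar n,n)$ with $n\in N(E)/N(\mathfrak o_E)$. So the trace is $\Omega_E(a_{\mathbf b},\Phi)$, where $\Phi(s)$ is the trace of $\iota\sigma\mathrm{Fr}$ on the stalk at $s\in S(F)$. We have

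(3) $\Phi=\phi\star\mathbf 1_{S(\mathfrak o)}$.

Indeed, a point of the convolution variety above $g$ is a factorization $g=g_1g_2$, taken modulo the positive loop group acting between the two factors. The map $\iota\sigma$ lifts to this variety as $(g_1,g_2)\mapsto({}^\tau g_2,{}^\tau g_1)$. The points above $s$ fixed by $\iota\sigma\mathrm{Fr}$ are the cosets $G(\mathfrak o_E)g_2$ in $G(E)$ such that $s\in S(\mathfrak o)\cdot g_2$.

At such a point, $\iota\sigma\mathrm{Fr}$ exchanges the two tensor factors of the stalk. These lie in even degrees, so the trace is that of the square $\mathrm{Fr}^2$ on one factor. It equals $\phi(g_2^{-1})$. Summing over the cosets gives (3).

Finally, $(-1)^m=\eta(\omega(a_{\mathbf b}))$. So (1) is the identity of Theorem B at $a_{\mathbf b}$.

Now let $m_i$, $D$ and the $u_j$ vary. We obtain a dense set of the $a\in t^\mu T(\mathfrak o)$ for which $\mu+2\lambda$ is a sum of simple coroots. For the other $\mu$, both sides vanish. We also obtain a dense set of the characters of conductor $\mathfrak o$. Both sides are locally constant in $a$ and $\psi$. This proves Theorem B in positive characteristic.

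### 3.5 Characteristic zero

We use two results on motivic exponential functions, valid when the residual characteristic exceeds a bound that depends on the function. Convergent integrals of such functions are again of this type [CGH]. Whether such a function vanishes identically, for all additive characters of a given conductor, depends only on the residue field ([CL], Theorem 9.2.4).

To obtain a single $p_0$, we must put a spanning set of $\mathcal H_E$ in one definable family. For dominant $\lambda$, let $\phi_\lambda\in\mathcal H_E$ and $h_\lambda\in\mathcal H_F$ have as Satake transform the irreducible character $\mathrm{ch}_\lambda$ of $\hat G$. Let $\varpi$ be a uniformizer.

The integral $\Omega(a,h\star\mathbf 1_{G(\mathfrak o)})$ depends only on the function $g\mapsto\int h(n^{-1}g)\psi_N(n)\,dn$. By the Casselman–Shalika formula ([CS], [NP]), this function is the same for $h_\lambda$ and for $q^{\langle\rho,\lambda\rangle}\mathbf 1_{\varpi^\lambda G(\mathfrak o)}$. The same argument applies over $E$. Hence
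$$\Omega(a,h_\lambda\star\mathbf 1_{G(\mathfrak o)})=q^{\langle\rho,\lambda\rangle}\iint\mathbf 1_{G(\mathfrak o)}({}^\tau n'an\varpi^\lambda)\,\psi_N(n'n)\,dn'\,dn,$$
$$\Omega_E(a,\phi_\lambda\star\mathbf 1_{S(\mathfrak o)})=q^{\langle2\rho,\lambda\rangle}\int\mathbf 1_{S(\mathfrak o)}(a\cdot n\varpi^\lambda)\,\psi_E(n)\,dn .$$

For arbitrary $\nu$, define $\mathrm{ch}_\nu$ by Weyl's formula. It is $0$ or $\pm\mathrm{ch}_{\nu'}$, where $\nu'$ is dominant and a piecewise affine function of $\nu$. Summing over the Weyl group, we have $\sum_we^{w\lambda}=\sum_w\mathrm{ch}_{w\lambda}$. These elements span $\mathcal H_E$, and $b$ sends them to $\sum_w\mathrm{ch}_{2w\lambda}$.

For them, the difference of the two sides of Theorem B is a signed sum of a bounded number of the integrals above, with integral powers of $q$. It is thus a motivic exponential function of $a$, $\lambda$, $\varpi$, and a non-square unit defining $E$. It vanishes in positive characteristic by 3.4. So it vanishes in characteristic zero when $p$ is large. $\square$

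## 4. Bessel distributions on the big cell

### 4.1 Statement

In this section $F$ is a $p$-adic field, with maximal ideal $\mathfrak p$, and we identify groups with their $F$-points. Let $(\pi,\mathcal V)$ be an admissible representation of $G$. Let $\xi$ be a linear form on $\mathcal V^\vee$ and $\xi'$ a linear form on $\mathcal V$. Assume that $N$ acts on $\xi$, and $\bar N$ on $\xi'$, by non-degenerate characters. For $f\in C_c^\infty(G)$ we have $\pi(f)\xi\in\mathcal V$, and we put $B(f)=\langle\pi(f)\xi,\xi'\rangle$.

**Theorem C.** *If $B$ vanishes on $C_c^\infty(G^\circ)$, then $B=0$.*

We argue by induction on the semisimple rank, the case of a torus being trivial. After passing to a subquotient, we may assume that the vectors $\pi(f)\xi$ fill $\mathcal V$ and that the vectors $\pi^\vee(f)\xi'$ fill $\mathcal V^\vee$. Then $B=0$ if and only if $\mathcal V=0$. We assume that $B$ vanishes on $G^\circ$.

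### 4.2 Jacquet modules

**Lemma.** *All proper Jacquet modules of $\mathcal V$ are zero.*

Proof. Let $LU$ be a proper standard parabolic subgroup. For $g\notin\bar ULU$, the character of $N$ is non-trivial on $N\cap g^{-1}\bar Ug$. So the $\pi(f)\xi$ with $f$ supported in $\bar ULU$ already fill the Jacquet module $\mathcal V_{\bar U}$ ([BH], Theorem 2.2).

Fix compactly supported smooth measures $\bar e$ on $\bar U$ and $e$ on $U$, such that $\bar e$ has mass $1$ and $e$ fixes $\xi$. For $f\in C_c^\infty(L)$, the image of $\pi(\bar e*f*e)\xi$ in $\mathcal V_{\bar U}$ is of the form $\pi_{\bar U}(f)\xi_L$. Here $N\cap L$ acts on $\xi_L$ by a non-degenerate character, and these vectors fill $\mathcal V_{\bar U}$. In the same way, $\xi'$ gives $\xi_L'$ for $(\mathcal V^\vee)_U$.

The two Jacquet modules are admissible, and Casselman's pairing puts them in duality ([C], §4.2). We obtain a distribution $B_L$ on $L$ as in 4.1, which is zero only if $\mathcal V_{\bar U}=0$. By induction, it suffices to show that $B_L(f)=0$ when $f$ is supported in the big cell of $L$.

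Let $K_L$ be a compact open subgroup under which $f$ is left invariant. Let $z$ be a central element of $L$ that strictly contracts $\bar U$. By the defining property of Casselman's pairing, for large $r$ the number $B_L(\delta_{z^r}*f)$ is the value of $B$ on a function supported in
$$\bar U\,K_L\,C\,z^r\,\bar C\ \mathrm{supp}(f)\,U .$$
Here $C\subset U$ and $\bar C\subset\bar U$ are compact sets independent of $r$. For large $r$, we have $C\,z^r\bar Cz^{-r}\subset\bar UK_LU$. The support is then contained in $\bar Uz^r\,\mathrm{supp}(f)\,U\subset G^\circ$.

So $B_L(\delta_{z^r}*f)=0$ for large $r$. Since $z$ acts invertibly on the finite-dimensional space $(\mathcal V_{\bar U})^{K_L}$, this also holds for $r=0$. $\square$

### 4.3 Characters that do not occur in $\mathcal V$

The next lemma is a form of the familiar principle that cuspidal representations contain no split stratum. We need it for every $p$.

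Fix a simple root $\alpha$. Let $Q=MU$ be the proper parabolic subgroup containing $T$ such that the roots of $U$ are the $\gamma$ with $\langle\alpha,\gamma^\vee\rangle>0$. Let $r$ be a large integer. Put $r_\gamma=r-\mathrm{val}\langle\alpha,\gamma^\vee\rangle$ for the roots of $U$, and $r_\gamma=r$ for the other roots.

Let $J_r$ be the group generated by $T_r=T(1+\mathfrak p^r)$ and the root subgroups $x_\gamma(\mathfrak p^{r_\gamma})$. It has an Iwahori factorization for every Borel subgroup containing $T$. The group generated by these root subgroups meets $T$ in the group generated by the $\gamma^\vee(1+\mathfrak p^{r_\gamma+r_{-\gamma}})$ ([BT], 6.4). On the latter group, $\alpha\equiv1$ modulo $\mathfrak p^{2r}$.

Let $\psi_0$ have conductor $\mathfrak o$. There is then a character $\vartheta$ of $J_r$, trivial on the root subgroups, such that
$$\vartheta(t)=\psi_0\big(\varpi^{-2r}(\alpha(t)-1)\big)\qquad(t\in T_r).$$

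**Lemma.** *For large $r$, the character $\vartheta$ does not occur in $\mathcal V$.*

Proof. We first show:

(1) an element $u\in U$ that intertwines $\vartheta$ belongs to $J_r$.

Extend $d\alpha$ to $\mathfrak g$ by zero on the root spaces. There is a constant $c$, independent of $r$, such that $\vartheta(\exp Y)=\psi_0(\varpi^{-2r}d\alpha(Y))$ for $Y\in\mathfrak p^{r+c}\mathfrak g(\mathfrak o)$. By duality of lattices, intertwining implies
$$\mathrm{Ad}^*(u)(d\alpha+Y_1)=d\alpha+Y_2,\qquad Y_1,Y_2\in\mathfrak p^{r-c}\mathfrak g^*(\mathfrak o).$$

Identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form. Then $d\alpha$ becomes a multiple $H$ of the coroot, with centralizer $M$. The adjoint map $G\times\mathrm{Lie}\,M\to\mathfrak g$ is submersive at $(1,H)$.

For small $Y$, consider the sum of the generalized eigenspaces of $\mathrm{ad}(H+Y)$ whose eigenvalues are close to those of $\mathrm{ad}\,H$ on $\mathrm{Lie}\,\bar Q$. By submersivity, this sum is $\mathrm{Ad}(u_Y)\mathrm{Lie}\,\bar Q$, where $Y\mapsto u_Y\in U$ is analytic and $u_0=1$. The displayed equation gives $uu_{Y_1}=u_{Y_2}$.

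Hence $u=\prod x_\gamma(a_\gamma)$ with $a_\gamma\in\mathfrak p^{r-c'}$, for a constant $c'$ independent of $r$. For large $r$, such an element normalizes $J_r$. For $y\in\mathfrak p^r$, the commutator relations give
$$\vartheta([u,x_{-\gamma}(y)])=\psi_0\big(\pm\varpi^{-2r}\langle\alpha,\gamma^\vee\rangle a_\gamma y\big).$$
This is trivial for all $y$ only if $a_\gamma\in\mathfrak p^{r_\gamma}$. This proves (1).

Suppose that $v\in\mathcal V$ is a non-zero $\vartheta$-eigenvector. Choose a $\vartheta^{-1}$-eigenvector $v'\in\mathcal V^\vee$ with $\langle v,v'\rangle=1$. By (1), the function $u\mapsto\langle\pi(u)v,v'\rangle$ on $U$ is the characteristic function of $U\cap J_r$. Its integral over a large compact subgroup is therefore non-zero. So $v$ has non-zero image in $\mathcal V_U$, which contradicts Lemma 4.2. $\square$

### 4.4 Proof of Theorem C

Suppose that $B\ne0$. Choose a Weyl group element $w$ of minimal length such that the support of $B$ meets $\bar NwTN$. Then $w\ne1$, so there is a simple root $\alpha$ with $w\alpha<0$.

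The cell $\bar NwTN$ is closed in the open set $G^\circ w$, and the other cells that meet this set have smaller length. So on $G^\circ w$, the distribution $B$ is carried by this cell. Write its points as $\bar nwtn$, with $n\in N\cap w^{-1}Nw$. By equivariance, $B$ is there the product of a non-zero distribution $\beta$ on $T$ with Haar measures in $\bar n$ and $n$, multiplied by characters.

The conjugate of $x_\alpha(u)$ by $wt$ lies in $\bar N$. On the support of $\beta$, the character of $\bar N$ on this conjugate is determined by the non-trivial character of $N$ on $x_\alpha(u)$. So $\alpha$ is constant on the support of $\beta$.

Let $t_0$ belong to this support, and take $r$ large. Factor $j\in J_r$ as $j=n_1tn_2$, with $n_1\in w^{-1}\bar Nw$, $t\in T_r$ and $n_2\in w^{-1}Nw$. If $wt_0j$ lies in the support of $B$, then $t_0t$ lies in that of $\beta$. In that case $\alpha(t)=1$, hence $\vartheta(j)=1$.

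The function $wt_0j\mapsto\vartheta(j)^{-1}$ on $wt_0J_r$ is killed by $B$, by Lemma 4.3. On the support of $B$ it agrees with $\mathbf 1_{wt_0J_r}$. So $B(\mathbf 1_{wt_0J_r})=0$.

This number is a non-zero multiple of $\beta(\mathbf 1_{t_0T_r})$. The lower bound on $r$ is uniform for $t_0$ in a compact set. Hence $\beta=0$, a contradiction. $\square$

## 5. Base change

### 5.1 Reductions

We now take the hypotheses of Theorem A. If the desired parameters over $E$ are Eisenstein, they belong to an automorphic representation, by [Lan], Proposition 2. We assume that they are not.

Choose a central extension $G'\to G$ by a split torus, with $G'_{der}$ simply connected. The pull-back of $\pi$ is cuspidal and generic. Its parameters over $E$ are trivial on the kernel. So any cuspidal representation of $G'(\mathbb A_E)$, or of a Levi subgroup, that gives these parameters is trivial on the kernel and descends. We may therefore assume that $G_{der}$ is simply connected.

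Write $\mathbb A=\mathbb A_F$ and $[H]=H(F)\backslash H(\mathbb A)$. Fix a non-trivial character $\psi$ of $F\backslash\mathbb A$. Choose the pinning so that $\varphi\mapsto\int_{[N]}\varphi\,\psi_N$ is non-zero on $\pi$. Let $\chi$ be the central character of $\pi$.

Choose a finite set of places $V$ containing the archimedean places and at least one place that is not split in $E$. We take $V$ so large that:

- all the data are unramified outside $V$, and Theorem B holds there;
- the Whittaker integral is non-zero on the vectors of $\pi$ fixed by $K^V=\prod_{v\notin V}G(\mathfrak o_v)$.

Let $\mathcal H_E^V$ be the spherical Hecke algebra of $G(\mathbb A_E)$ outside $V$.

### 5.2 The two Kuznetsov formulas

Put $\chi'=\chi\cdot(\eta\circ\omega)$, a character of $[Z]$. For Schwartz functions $f$ on $G(\mathbb A)$ and $\Phi$ on $S(\mathbb A)$, set
$$J(f)=\int_{[Z]}\int_{[N]^2}\sum_{\gamma\in G(F)}f(z\,{}^\tau n'\gamma n)\,\psi_N(n'n)\,\chi(z)^{-1}\,dn'\,dn\,dz,$$
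$$\Theta_\Phi(g)=\int_{[Z]}\sum_{s\in S(F)}\Phi(z\,(s\cdot g))\,\chi'(z)^{-1}dz,\qquad J_E(\Phi)=\int_{N(E)\backslash N(\mathbb A_E)}\Theta_\Phi(n)\,\psi_E(n)\,dn .$$
The measures on the unipotent groups are the products of the local measures.

The function $\Theta_\Phi$ has moderate growth on $G(E)\backslash G(\mathbb A_E)$ and central character $\chi_E=\chi\circ N_{E/F}$. If $R$ denotes right translation, then $\Theta_{\phi\star\Phi}=R(\phi)\Theta_\Phi$. We have

(1) $J_E(\Phi)=J(f)$, if $\Phi$ and $f$ match at every place and are supported in the big cell at one place.

Indeed, only the rational points of the big cell contribute, and the unipotent groups act freely on them. Thus
$$J(f)=\int_{[Z]}\sum_{a\in T(F)}\Omega(az,f)\,\chi(z)^{-1}dz,$$
and there is a similar formula for $J_E(\Phi)$. We conclude because $\eta(\omega(a))=1$ for $a\in T(F)$.

Let $\mathscr L=L^2(G(F)\backslash G(\mathbb A),\chi)$, and put $C(g)={}^\tau g^{-1}$. Since $[N]$ is compact, we can define distribution vectors $\xi,\xi'$ of $\mathscr L$ by
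$$\langle\varphi,\xi\rangle=\int_{[N]}\varphi(n)\psi_N(n)\,dn,\qquad\langle\varphi,\xi'\rangle=\int_{[N]}\varphi(C(n))\psi_N(n)^{-1}dn .$$
The definition of $J$ then reads
$$(2)\qquad J(f)=\langle R(f^\vee)\xi',\xi\rangle .$$

Let $\dot w_0\in G(F)$ be the Tits representative of the longest element of the Weyl group. It conjugates $x_i(u)$ to $y_{i^*}(-u)$, where $i\mapsto i^*$ is the opposition involution. On the other hand, $C(x_i(u))=y_i(u)$. Hence
$$(3)\qquad \xi'=R(\dot w_0)\xi .$$

### 5.3 Choice of the test functions

Let $\mathscr W\subset\mathscr L^{K^V}$ be the largest subspace that is $\pi_\infty$-isotypic and on which $b(\mathcal H_E^V)$ acts by the same character as on $\pi$. Let $\mathrm P$ be the orthogonal projection onto $\mathscr W$. It commutes with $G(F_V)$. For $f$ bi-invariant under $K^V$, put
$$B(f)=\langle \mathrm P\,R(f^\vee)\xi',\xi\rangle .$$

**Lemma.** *There is a function $f=\bigotimes f_v$, equal to $\mathbf 1_{K^V}$ outside $V$, such that $B(f)\neq0$ and $f_v$ is supported in the big cell at every non-split place $v\in V$.*

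Proof. Take $f^\vee=h^**h*\delta_{\dot w_0^{-1}}$, where $h=h_V\otimes\mathbf 1_{K^V}$ and $h^*$ is the adjoint function. By 5.2(3), $B(f)=\|\mathrm PR(h)\xi\|^2$. This is non-zero for some $h$, since $\xi$ is non-zero on $\pi^{K^V}\subset\mathscr W$.

By density, $B(f)\ne0$ for some factorizable $f$ whose archimedean component is finite on both sides under a maximal compact subgroup.

Let $v\in V$ be non-split. It is a finite place. Consider the vectors of $\mathscr W$ with given level away from $v$ and given archimedean $K$-types. By Harish-Chandra's finiteness theorem for automorphic forms, their smooth part is an admissible representation of $G(F_v)$. So when only $f_v$ varies, $B$ is the complex conjugate of a distribution of the kind considered in 4.1.

By Theorem C, we may replace $f_v$ by a function supported in the big cell while keeping $B(f)\neq0$. We do this at each non-split place of $V$ in turn. $\square$

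Fix such an $f$. Define $\Phi=\bigotimes\Phi_v$ as follows. At the split places, $\Phi_v=f_v$. At the non-split places of $V$, $\Phi_v$ is given by 1.2(2). At the other places, $\Phi_v=\mathbf 1_{S(\mathfrak o_v)}$.

### 5.4 Separation of the spectrum

Let $\Pi^0$ be an irreducible admissible representation of $G(\mathbb A_E)$, with central character $\chi_E$, chosen as follows:

- outside $V$, it is spherical with the desired parameters;
- at infinity, it is $(\pi_\infty^\vee\circ C)\otimes\pi_\infty$, where we use $G(E_\infty)=G(F_\infty)^2$;
- at the finite places of $V$, it is arbitrary.

Choose a compact open subgroup at the finite places of $V$ that fixes $\Phi$ and has non-zero invariants in $\Pi^0$. Let $e$ be its idempotent.

Let $\mathscr A$ be the span of the functions $\phi=\phi_\infty\otimes e\otimes h$, where $\phi_\infty$ is a Schwartz function on $G(E_\infty)$ and $h\in\mathcal H_E^V$. Define $\phi\star f$ by letting $\phi_\infty$ act on $f_\infty$ through 1.2(1), and $b(h)$ act on $\mathbf 1_{K^V}$.

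By Theorem B, the functions $\phi\star\Phi$ and $\phi\star f$ match at every place. They are supported in the big cell at a non-split place of $V$. So 5.2(1) gives
$$(1)\qquad J_E(\phi\star\Phi)=J(\phi\star f)\qquad(\phi\in\mathscr A).$$
We also have

(2) $B(\phi\star f)$ depends only on the operator $\Pi^0(\phi)$.

Indeed, $b(h)$ acts on $\mathscr W$ by the eigenvalue of $h$ on $\Pi^0$. At infinity,
$$\pi_\infty((\phi_\infty\star f_\infty)^\vee)=\int\phi_\infty(g',g)\,\pi_\infty(g)\,\pi_\infty(f_\infty^\vee)\,\pi_\infty(C(g'))^{-1}\,dg'\,dg,$$
and this is the action of $\phi_\infty$ in $\Pi^0_\infty$.

Let $\mathscr A_1=C_c^\infty(G(F_\infty))\otimes\mathcal H_E^V$. It acts on $\mathscr A$ by left convolution, through the second factor of $G(E_\infty)$.

**Lemma.** *If $\phi\in\mathscr A$ and $B(\phi\star f)\ne0$, there is $\alpha\in\mathscr A_1$ such that $J((\alpha*\phi)\star f)\neq0$.*

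Proof. The algebra $\mathscr A_1$ acts on $\mathscr L^{K^V}$ through $b$, as a non-degenerate $*$-algebra of operators $R(\alpha)$. Its commutant preserves $\mathscr W$. By von Neumann's density theorem, $\mathrm P$ lies in its weak closure.

Put $u=R((\phi\star f)^\vee)\xi'$, a smooth vector of $\mathscr L$. Suppose that the conclusion fails. By 5.2(2), $\langle R(\alpha_1)R(\alpha_2)u,\xi\rangle=0$ for all $\alpha_1,\alpha_2\in\mathscr A_1$. On vectors of the level of $u$, the form $\langle R(\alpha_1)\,\cdot\,,\xi\rangle$ is continuous for the $L^2$ norm. We may therefore replace $R(\alpha_2)$ by $\mathrm P$.

Now let $\alpha_1$ run through an approximate identity. We get $\langle\mathrm Pu,\xi\rangle=0$, that is, $B(\phi\star f)=0$. This is a contradiction. $\square$

### 5.5 Proof of Theorem A

The parameters of $\Pi^0$ are not Eisenstein. We may therefore apply the theorem of Beuzart-Plessis, Liu, Zhang and Zhu ([BLZZ], Theorems 1.1 and 3.6). It provides a multiplier $\mu$, which is a finite sum of tensor products of archimedean multipliers and elements of $\mathcal H_E^V$. It preserves $\mathscr A$, and for every $\phi\in\mathscr A$ it has the following two properties:

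- $\Pi^0(\mu\phi)=\Pi^0(\phi)$;
- $R(\mu\phi)$ maps $L^2(G(E)\backslash G(\mathbb A_E),\chi_E)$ into the sum of the cuspidal representations that agree with $\Pi^0$ at almost all places.

Take $\phi=\phi_\infty\otimes e\otimes1$, with $\phi_\infty$ close enough to the Dirac measure that $B(\phi\star f)\ne0$. By 5.4(2), $B((\mu\phi)\star f)\ne0$. By Lemma 5.4 and 5.4(1), there is $\alpha\in\mathscr A_1$ such that $\phi'=\alpha*\mu\phi$ satisfies $J_E(\phi'\star\Phi)\ne0$. In other words, $R(\phi')\Theta_\Phi$ has a non-zero Whittaker coefficient.

The operator $R(\phi')$ has the second property above. Truncate $\Theta_\Phi$ to larger and larger sets that are compact modulo the centre. This exhibits $R(\phi')\Theta_\Phi$ as a locally uniform limit of cuspidal functions, so it is cuspidal. It has uniform moderate growth, hence is rapidly decreasing, and it is a smooth vector of the cuspidal spectrum.

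Decompose the cuspidal spectrum into irreducible summands. There is a summand $\Pi$ such that the component of $R(\phi')\Theta_\Phi$ in $\Pi$ has a non-zero Whittaker coefficient. Then $\Pi$ is globally generic. Since $\Pi(\phi')\neq0$, it agrees with $\Pi^0$ at almost all places. So $\Pi$ is a weak base change of $\pi$.

Finally, $\Theta_\Phi$ pairs non-trivially with some $\varphi\in\Pi$. Unfold this pairing along the orbits of $Z(F)\times G(E)$ in $S(F)$. The term indexed by $s$ factors through the integrals $\int_{[G_s]}\varphi(hg)\,dh$. One of these periods is therefore non-zero. $\square$
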